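\documentclass[12pt,a4paper]{amsart}
\usepackage[text={16cm,24.5cm}]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\pos}{pos}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Erd\H{o}s--Szekeres Numbers in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A finite point set is in \emph{convex position} if each of its points is a vertex of its
  convex hull. The \emph{Erd\H{o}s--Szekeres number} $\ES_d(n)$ is the least $N$ such that
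  any $N$ points in general position in $\RR^d$ include $n$ points in convex position. We
  show that $\ES_d(n)$ has order $d$ if $n>d$ and $n/d$ is bounded, and that it is at most
  $d$ times a quasi-polynomial function of $n/d$ for all $n\le 2^d$.
\end{abstract}

\maketitle

\section{Introduction}

The numbers $\ES_d(n)$ go back to the paper of Erd\H{o}s and Szekeres from
1935~\cite{ES35}. In the plane we have $\ES_2(n)=2^{n+o(n)}$ by a theorem of
Suk~\cite{Suk17}. For fixed $d\ge3$, K\'arolyi and Valtr~\cite{KV03} gave a lower bound
which is exponential in $n^{1/(d-1)}$, and Pohoata and Zakharov~\cite{PZ22} proved the
upper bound $2^{o(n)}$. Very recently, Shao~\cite{Shao26} improved the latter to
\begin{equation}\label{eq:shao}
  \ES_d(n)\ \le\ \ES_3(n)\ \le\ 2^{O(n^{32/33}\log n)} \qquad\text{for all } d\ge 3\,.
\end{equation}
These upper bounds make no use of any dimension beyond the third. Here we ask what happens
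if the dimension grows together with $n$.

Up to about $n=3d/2$ the answer is known: by results of Bisztriczky and
Soltan~\cite{BS94}, Bisztriczky and Harborth~\cite{BH95}, and Morris and
Soltan~\cite{MS00} we have $\ES_d(n)=2n-d-1$ for $d+2\le n\le 3d/2+1$. Morris and Soltan
conjectured that the sequence continues according to
\begin{equation}\label{eq:MS}
  \ES_d(n)\ =\ 4\ES_d(n-d)-3 \qquad\text{for } n>\lfloor(3d+1)/2\rfloor\,.
\end{equation}
For instance, this predicts $\ES_d(2d+1)=4d+1$, which is true for $d=2$ and, by a
computation of Scheucher~\cite{Scheucher21}, for $d=3$. The theorem of Pohoata and Zakharov
refutes \eqref{eq:MS} if $d\ge3$ is fixed and $n$ is large. It leaves open the other
prediction contained in \eqref{eq:MS}, namely that $\ES_d(n)$ is linear in $d$ as long as
$n/d$ stays bounded. Even for $n=2d$ we know of no earlier estimate substantially better
than \eqref{eq:shao}. K\'arolyi's inequality $\ES_d(n)\le\ES_{d-1}(n-1)+1$ from
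\cite{Karolyi01} only affects the constant in the exponent.

We prove that the growth is indeed linear. More generally, we show that
\[
  \ES_d(n)\ \le\ d\cdot 2^{O(\ell^3\log\ell)} \qquad\text{for } d<n\le 2^d\,,
  \text{ where } \ell=\log(4n/d)\,.
\]
So the Erd\H{o}s--Szekeres numbers are quasi-polynomial in $n$ as soon as $d\ge\log n$. It
follows that the values conjectured by Morris and Soltan are upper bounds, up to one
absolute factor, for all $d\ge3$ and all $n$. Another consequence is that $O(d)$ points
force an empty polytope with $2d+1$ vertices. Our constants are large, and we do not decide
whether $\ES_d(2d+1)$ equals $4d+1$.

The argument has two stages, and Section~\ref{sec:tools} provides the tools for both. The
first stage takes place in logarithmic dimension. We grow a random binary tree of depth $L$
whose nodes are simplices, chosen in such a way that any given hyperplane is unlikely to
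meet them. Seen from one leaf, all other leaves lie in only $L$ of these simplices, and the
simplices behave like $L$ single points. This yields $2^L$ points in convex position, each
with a tangent cone close to an $L$-dimensional subspace
(Proposition~\ref{prop:thin}). The second stage gains the factor $d$. After a projective
transformation into isotropic position, either many points are far from one another, which
is the easy case, or there are $\Omega(d)$ small clusters which are almost orthogonal. We
apply the first stage to each cluster. Since the tangent cones are so thin, a single
Gaussian projection lets us merge the results (Proposition~\ref{prop:clusters}).

Several ideas in this plan have a history. Subsets which behave like single points are the
subject of the same-type lemma of B\'ar\'any and Valtr~\cite{BV98}; see Bukh and
Vasileuski~\cite{BV24} for polynomial bounds. Assembling a convex set from caps in separate
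clusters is the strategy of \cite{Suk17,PZ22,Shao26}, and Shao also encloses the clusters
in simplices few of which meet any one plane. Binary hierarchies of points occur in the
construction of K\'arolyi and Valtr. Selecting vectors by a Gaussian threshold is familiar
from the rounding procedure of Karger, Motwani, and Sudan~\cite{KMS98}.

\section{Random Simplices and Isotropic Position}\label{sec:tools}

A finite subset of $\RR^k$ is in \emph{general position} if any $k+1$ or fewer of its points
are affinely independent. Simplices are closed and full-dimensional, and hyperplanes are
affine. We write $|\cdot|$ for the Euclidean norm, $\#$ for the cardinality, and $\log$ for
the binary logarithm. All implicit constants are absolute.

We will use two classical results. The $\varepsilon$-net theorem of Haussler and
Welzl~\cite{HW87}, see also \cite[Theorem~10.2.4]{Matousek02}, concerns a family of
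measurable sets of VC-dimension at most $m$ in a probability space. It says that for
$0<\varepsilon\le1/2$ there are $O((m/\varepsilon)\log(1/\varepsilon))$ points such that
each member of the family of measure at least $\varepsilon$ contains one of them. Sion's
minimax theorem~\cite{Sion58} says that $\sup_\mu\inf_\nu f(\mu,\nu)=\inf_\nu\sup_\mu
f(\mu,\nu)$ if $\mu$ ranges over a compact convex set and $\nu$ over a convex set, both in
topological vector spaces, provided that $f$ is concave and upper semicontinuous in $\mu$
as well as convex and lower semicontinuous in $\nu$.

The following is a fractional form of Matou\v{s}ek's partition theorem~\cite{Matousek92},
obtained from cuttings by random sampling as in \cite{Clarkson87,HW87}. We give the proof
since the dependence on the dimension matters to us.

\begin{lemma}\label{lem:simplex}
  There is a constant $c_1$ with the following property. Let $k\ge2$,
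  $0<\varepsilon\le1/2$, and $R=(k/\varepsilon)^{c_1k}$. For each set $P\subset\RR^k$ of at
  least $R$ points in general position there is a random simplex $\Delta$, taking finitely
  many values, such that always $\#(P\cap\Delta)\ge\#P/R$, and such that each hyperplane
  meets $\Delta$ with probability at most $\varepsilon$.
\end{lemma}

\begin{proof}
  Fix a simplex $\Sigma\supset P$, and let $\cH$ be the compact space of all hyperplanes
  meeting~$\Sigma$. For a simplex $\Delta\subseteq\Sigma$ the hyperplanes meeting $\Delta$
  form a closed subset $\cH_\Delta$. Call $\Delta$ \emph{heavy} if it contains at least
  $\#P/R$ points of $P$. We first show that for each Borel probability measure $\mu$ on
  $\cH$ there is a heavy simplex with $\mu(\cH_\Delta)\le\varepsilon/2$.

  For $p,q\in\Sigma$ let $\cH(p,q)$ be the set of hyperplanes which strictly separate $p$
  from $q$. An arrangement of $s\ge k$ hyperplanes has at most
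  $\sum_{i\le k}2^i\binom si\le(2es/k)^k$ faces. Hence the sets $\cH(p,q)$ cut out at most
  $(2es/k)^{2k}$ subsets of these $s$ hyperplanes, and so their VC-dimension is $O(k)$. The
  $\varepsilon$-net theorem gives $s\le(k/\varepsilon)^{O(1)}$ hyperplanes such that
  $\mu(\cH(p,q))<\varepsilon/(2k^2)$ whenever none of them strictly separates $p$ from $q$.

  These hyperplanes cut $\Sigma$ into at most $(s+1)^k$ polytopes with at most $s+k+1$
  facets each. In a complete flag of such a polytope each face arises from the next larger
  one by intersecting with a facet. So its barycentric subdivision has at most $(s+k+1)^k$
  maximal cells. Altogether, $\Sigma$ is covered by at most $J=(s+k+1)^{2k}$ simplices, and
  one of them, say $\Delta_0$, contains at least $\#P/J$ points of $P$. At most $k(k+1)$ of
  these lie on its boundary. We choose $c_1$ such that $R\ge2k(k+1)J$. Then the interior of
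  $\Delta_0$ contains at least $\#P/(2J)$ points of $P$, and shrinking $\Delta_0$ slightly
  gives a heavy simplex $\Delta$ in that interior. A hyperplane meeting $\Delta$ strictly
  separates two vertices of $\Delta_0$, and none of our $s$ hyperplanes does. Therefore
  $\mu(\cH_\Delta)\le\binom{k+1}2\varepsilon/(2k^2)\le\varepsilon/2$.

  Now let $\nu$ range over the finitely supported probability distributions on the heavy
  simplices, with the $\ell_1$-topology, and put
  $f(\mu,\nu)=\sum_\Delta\nu(\Delta)\mu(\cH_\Delta)$. This function is affine in each
  argument and continuous in $\nu$. The measures $\mu$ form a weakly compact set, and $f$ is
  upper semicontinuous in $\mu$ as the sets $\cH_\Delta$ are closed. By the minimax theorem
  there is a $\nu$ with $f(\mu,\nu)\le\varepsilon$ for all $\mu$. Taking for $\mu$ the Dirac
  measures proves the claim.
\end{proof}

A function on $(\RR^k)^L$ is \emph{multi-affine} if it is affine in each of its $L$
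arguments. The next lemma says that such a function rarely vanishes on a product of random
simplices. It is an explicit special case of the kind of regularity studied by Fox, Pach,
and Suk~\cite{FPS16}.

\begin{lemma}\label{lem:multi-affine}
  Let $k\ge2$, and let $\Delta_1,\dots,\Delta_L$ be independent random simplices in $\RR^k$,
  each of which meets any given hyperplane with probability at most $\varepsilon$. Let
  $\omega:(\RR^k)^L\to\RR$ be multi-affine and not identically zero. Then $\omega$ has a
  zero in $\Delta_1\times\dots\times\Delta_L$ with probability at most
  $(k+1)^L\varepsilon$.
\end{lemma}

\begin{proof}
  For $L=1$ the zero set is empty or a hyperplane. Let $L\ge2$, write
  $\Pi=\Delta_1\times\dots\times\Delta_{L-1}$, and let $v$ be the lexicographically first
  vertex of $\Delta_L$. We exclude three events. The first is that $\omega(\cdot,v)$
  vanishes identically. The points $v$ with this property lie in a hyperplane, so the
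  probability is at most $\varepsilon$. The second is that $\omega(\cdot,v)$ does not vanish
  identically but has a zero in $\Pi$. Conditioning on $\Delta_L$, induction bounds its
  probability by $(k+1)^{L-1}\varepsilon$. The third is that, for one of the $(k+1)^{L-1}$
  vertices $b$ of $\Pi$, the affine function $\omega(b,\cdot)$ does not vanish identically
  but has a zero in $\Delta_L$. Conditioning on $\Pi$, we get the bound
  $(k+1)^{L-1}\varepsilon$ again. The three bounds sum to at most $(k+1)^L\varepsilon$.

  If none of these events occurs then the numbers $\omega(b,v)$ are non-zero and of one
  sign, and each function $\omega(b,\cdot)$ keeps that sign on $\Delta_L$. Being
  multi-affine, $\omega$ has this sign on all of $\Pi\times\Delta_L$.
\end{proof}

For the second stage it is convenient to pass from points to vectors. A finite set
$V\subset\RR^{d+1}$ of vectors is in \emph{general position} if any $d+1$ or fewer of them
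are linearly independent. It is in \emph{convex position} if for each $v\in V$ there is a
linear form which vanishes at $v$ and is positive on $V\setminus\{v\}$. Both properties are
preserved by linear isomorphisms and by scaling each vector with its own positive factor.
For the homogenizations $(1,p)$ of points $p\in\RR^d$ they agree with the affine notions.
It will always be clear whether points or vectors are meant.

A set $V$ of $N$ unit vectors in $\RR^{d+1}$ is \emph{isotropic} if
\begin{equation}\label{eq:isotropic}
  \sum_{v\in V}\scp uv^2\ =\ \frac N{d+1} \qquad\text{for each unit vector } u\,.
\end{equation}
By a theorem of Forster we may always assume this.

\begin{theorem}[{\cite[Theorem~4.1]{Forster02}}]\label{thm:forster}
  For each set $V$ of at least $d+1$ vectors in general position in $\RR^{d+1}$ there is an
  invertible linear map $B$ such that the vectors $Bv/|Bv|$, for $v\in V$, form an isotropic
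  set.
\end{theorem}

A set of unit vectors is \emph{$\delta$-separated} if any two of them have distance at
least~$\delta$. It is a \emph{$\delta$-cluster} with \emph{center} $c$ if $c$ is a unit
vector within distance $\delta$ of all its members. For example, a set which is split evenly
into $d+1$ very small clusters around an orthonormal basis satisfies \eqref{eq:isotropic}
approximately. In the absence of large separated subsets a part of this picture is always
present.

\begin{lemma}\label{lem:dichotomy}
  Let $V$ be an isotropic set of $N$ vectors in $\RR^{d+1}$, let $D$ be a positive integer,
  and let $0<\delta\le1/400$. Then $V$ contains
  \begin{enumerate}
  \item a $\delta$-separated set of at least $N/(2D)$ vectors, or
  \item at least $d/320000$ pairwise disjoint $\delta$-clusters of $D$ vectors each, such
    that the centers $c,c'$ of any two of them satisfy $|\scp c{c'}|\le1/200$.
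  \end{enumerate}
\end{lemma}

\begin{proof}
  Take a maximal family of disjoint $\delta$-clusters of size $D$ in $V$. Suppose that at
  least $N/2$ vectors remain uncovered. By maximality, each of these is within distance
  $\delta$ of fewer than $D$ uncovered vectors, itself included. A greedy choice gives~(1).

  Otherwise the family has more than $N/(2D)$ members. Fix the center $c$ of one of them.
  If the center $c'$ of a member satisfies $|\scp c{c'}|>1/200$ then $|\scp cv|>1/400$ for
  all $D$ vectors $v$ of that member. By \eqref{eq:isotropic} there are at most
  $160000N/(dD)$ such members, including the one we started with. A greedy choice
  gives~(2).
\end{proof}

\begin{lemma}\label{lem:separated}
  Let $0<\delta\le1$. Each $\delta$-separated set $W$ of unit vectors has a subset in convex
  position of size at least $\delta^2\#W/16$.
\end{lemma}

\begin{proof}
  For a standard Gaussian vector $g$ let $S$ be the set of $w\in W$ with
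  $1\le\scp gw\le1+\delta^2/2$. The normal density exceeds $1/8$ on $[1,3/2]$, whence
  $\#S\ge\delta^2\#W/16$ for some~$g$. For $v\in S$ the linear form
  $f(z)=\scp gz-\scp gv\scp vz$ vanishes at $v$. Any other $w\in S$ satisfies
  $\scp vw\le1-\delta^2/2$, and thus $f(w)\ge1-(1+\delta^2/2)(1-\delta^2/2)>0$.
\end{proof}

\section{Large Subsets in Convex Position}

This is our main result.

\begin{theorem}\label{thm:main}
  There is a constant $C$ such that for all $d\ge2$ and $d<n\le2^d$ we have
  \[
  \ES_d(n)\ \le\ d\cdot2^{C\ell^3\log\ell}\,, \qquad\text{where } \ell=\log(4n/d)\,.
  \]
\end{theorem}

Some restriction on $n$ is necessary in view of the lower bound in~\cite{KV03}. Before we
start with the proof we observe that, even for $n$ polynomial in $d$, one cannot hope for a
bound which is linear in $n$.

\begin{example}\label{ex:lower}
  Let $d\ge2$ and $h\ge1$, and consider the $dh^2$ distinct points
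  \[
  p(u,v)\ =\ \bigl(6^{2iu-i^2v}\bigr)_{i=1,\dots,d} \qquad\text{for }
  (u,v)\in\{1,\dots,dh\}\times\{1,\dots,h\}\,.
  \]
  For any positive integers $t_0,\dots,t_d$ the point $p(u,v)$ lies in the interior of the
  convex hull of the points $p(u+jt_j,v+t_j)$, where $j=0,\dots,d$. To see this, homogenize
  by admitting $i=0$, and divide each coordinate by that of $p(u,v)$. Up to positive factors
  the $d+1$ points become the columns of the matrix $M=(6^{-t_j(i-j)^2})_{i,j}$. Its
  diagonal entries are $1$, and in each row the other entries sum to at most $2/5$. So $M$
  is invertible, and the solution of $M\lambda=(1,\dots,1)$ satisfies
  $|\lambda_j-1|\le2/3$ for all $j$.

  These relations survive a small perturbation into general position. Hence each point of a
  subset in convex position is the last point of that subset on a line of direction $(j,1)$
  in the $(u,v)$-plane, for some $j\in\{0,\dots,d\}$. At most $2dh$ lines of each direction
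  meet the grid. This shows that
  \[
  \ES_d(n)\ >\ d\left\lfloor\frac{n-1}{2d(d+1)}\right\rfloor^2\,.
  \]
\end{example}

The first stage of the proof yields more than convex position. The \emph{tangent cone} of a
finite set $X\subset\RR^k$ at $x\in X$ is $C_x=\pos\{y-x\mid y\in X\}$. It is pointed if and
only if $x$ is a vertex of the convex hull. From now on let $\theta=1/250$. We call $X$
\emph{$L$-thin} if for each $x\in X$ the cone $C_x$ is pointed and there is an
$L$-dimensional linear subspace $E_x$ which forms an angle of at most $\theta$ with each
non-zero vector of $C_x$. The model case is the vertex set of an $L$-dimensional polytope
in $\RR^k$.

\begin{proposition}\label{prop:thin}
  There is a positive integer $c_2$ such that for $2\le L\le k$ each set of at least
  $D(k,L):=k^{c_2kL^2}$ points in general position in $\RR^k$ contains an $L$-thin subset of
  size~$2^L$.
\end{proposition}

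\begin{proof}
  Put $\varepsilon=\theta/(4(2k+2)^L)$, and let $R=k^{O(kL)}$ be as in
  Lemma~\ref{lem:simplex}. Choose $c_2$ such that $D(k,L)\ge R^L$. Let $P$ be the given set.
  For each subset of $P$ with at least $R$ points fix a distribution of simplices as
  in that lemma.

  We assign a set $P_w$ to each binary word $w$ of length at most $L$, starting with $P$ for
  the empty word. If $w$ has length less than $L$, draw two simplices $\Delta_{w0}$ and
  $\Delta_{w1}$ from the distribution belonging to $P_w$, independently and with fresh
  randomness. Put $P_{w0}=P_w\cap\Delta_{w0}$ and $P_{w1}=P_w\cap\Delta_{w1}$. A word of
  length $i$ receives at least $R^{L-i}$ points, so the process is well-defined. For each
  word $w$ of length $L$ let $x_w$ be the lexicographically first point of $P_w$.

  Fix a word $w$ of length $L$, and abbreviate $x=x_w$. For $i=1,\dots,L$ let $\Delta^i$ be
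  the simplex of the word which arises from the first $i$ letters of $w$ by changing the
  $i$th letter. For each word $w'\ne w$ of length $L$ the point $x_{w'}$ lies in one of
  $\Delta^1,\dots,\Delta^L$. Condition on the simplices of all non-empty prefixes of $w$,
  including $w$ itself. Then $x$ is determined, while $\Delta^1,\dots,\Delta^L$ are
  independent and satisfy the hypothesis of Lemma~\ref{lem:multi-affine}. Consider the map
  \[
  \Omega(b_1,\dots,b_L)\ =\ (b_1-x)\wedge\dots\wedge(b_L-x)\ \in\ {\textstyle\bigwedge^L}\RR^k\,.
  \]
  For each non-zero $\varphi\in\bigwedge^L\RR^k$ the function $\scp\varphi\Omega$ is
  multi-affine and not identically zero. So it has a zero in
  $\Pi_w=\Delta^1\times\dots\times\Delta^L$ with probability at most $(k+1)^L\varepsilon$.

  For a given outcome of the whole process let $\rho_w$ be the probability that
  $\scp\varphi\Omega$ has a zero in $\Pi_w$ if $\varphi$ is a uniformly random unit vector.
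  By Fubini's theorem the expectation of $\sum_w\rho_w$ is at most
  $2^L(k+1)^L\varepsilon=\theta/4$. We fix an outcome with $\rho_w\le\theta/4$ for all~$w$.

  Now $\Omega$ has no zero in $\Pi_w$, since otherwise $\rho_w=1$. In particular, $x$ lies in
  none of the $\Delta^i$, and so the $2^L$ points $x_w$ are distinct. Let $X$ be the set of
  these points. If two values of $\Omega$ on $\Pi_w$ form an angle $\alpha$ then $\varphi$
  takes opposite signs on them with probability $\alpha/\pi$. As $\Pi_w$ is connected we
  obtain $\alpha\le\pi\rho_w\le\theta$. For $b\in\Pi_w$ let $E(b)$ be the span of
  $b_1-x,\dots,b_L-x$. The cosine of the angle between $\Omega(b)$ and $\Omega(b')$ is, up to
  sign, the determinant of the orthogonal projection from $E(b)$ to $E(b')$. The singular
  values of this projection are at most $1$, so each of them is at least $\cos\theta$. Fix
  any $b'\in\Pi_w$ and put $E_x=E(b')$. Then each non-zero vector of each $E(b)$ forms an
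  angle of at most $\theta$ with $E_x$.

  Finally, take a non-trivial non-negative combination of the vectors $y-x$ with
  $y\in X\setminus\{x\}$. Collecting the terms in each $\Delta^i$ we can write it as
  $\sum_i\lambda_i(b_i-x)$ with $b\in\Pi_w$ and with $\lambda_i\ge0$ not all zero. This vector
  lies in $E(b)$, and it is non-zero because $\Omega(b)\ne0$. Hence $C_x$ is pointed, and $X$
  is $L$-thin.
\end{proof}

\begin{corollary}\label{cor:quasi-polynomial}
  For $2\le L\le d$ we have $\ES_d(2^L)\le L^{c_2L^3}$.
\end{corollary}

\begin{proof}
  A generic projection to $\RR^L$ preserves general position, and points whose images are in
  convex position are in convex position themselves. Apply Proposition~\ref{prop:thin} with
  $k=L$.
\end{proof}

Thinness is useful since it leaves much freedom in the choice of a supporting hyperplane.

\begin{lemma}\label{lem:normal}
  Let $X\subset\RR^k$ be $L$-thin, and let $x\in X$. Let $u$ be a unit vector whose
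  orthogonal projection to $E_x$ has length at most $0.105$. Then there is a vector $a$ with
  $|a-u|\le0.11$ and $\scp a{y-x}>0$ for all $y\in X\setminus\{x\}$.
\end{lemma}

\begin{proof}
  Let $z$ be the point of the closed convex cone $-C_x$ nearest to $u$. Then $u-z$ is
  orthogonal to $z$ and has non-negative scalar product with all of $C_x$. Decomposing $z$
  along $E_x$ and its orthogonal complement gives
  $|z|^2=\scp uz\le(0.105+\sin\theta)|z|$, whence $|z|\le0.109$. As $C_x$ is pointed, some
  vector has positive scalar product with all of $C_x\setminus\{0\}$. Adding a small
  positive multiple of it to $u-z$ yields $a$.
\end{proof}

We come to the second stage. It rests on comparing two exponentials: a cluster offers $2^L$
points, and it will be used with probability about $e^{-0.67L}$.

\begin{proposition}\label{prop:clusters}
  Let $L\ge10^4$ be an integer with $k:=100L\le d$, and put $\delta=1/(4\sqrt k)$ and
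  $D=2D(k,L)$. Let $V$ be a set of unit vectors in general position in $\RR^{d+1}$. Suppose
  that $V$ contains $t$ pairwise disjoint $\delta$-clusters of size $D$ such that the centers
  $c,c'$ of any two of them satisfy $|\scp c{c'}|\le1/200$. Then $V$ has a subset in convex
  position of size at least
  \[
  t\cdot\frac{e^{L/50}}{7000L}\,.
  \]
\end{proposition}

\begin{proof}
  Let $A$ be one of the clusters and $c$ its center. Each $v\in A$ is a positive multiple of
  a unique vector $c+y_v$ with $y_v\perp c$, and we have $|y_v|\le2\delta\le1/2000$. Let
  $\Gamma$ be a $k\times(d+1)$-matrix with independent standard normal entries, and let
  $e_1$ be the first unit vector of $\RR^k$. Call $B\subseteq A$ a \emph{$\Gamma$-cap} if for
  each $v\in B$ we have $|\Gamma y_v|\le1$, and there is an $a\in\RR^k$ with
  \begin{equation}\label{eq:cap}
    |a-e_1|\ \le\ 0.11 \qquad\text{and}\qquad
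    \scp a{\Gamma y_w-\Gamma y_v}\ >\ 0 \quad\text{for all } w\in B\setminus\{v\}\,.
  \end{equation}
  Let $m_A(\Gamma)$ be the largest size of a $\Gamma$-cap in $A$. This is a semialgebraic,
  and hence measurable, function of $\Gamma$.

  We claim that the expectation of $m_A$ is at least $0.045\cdot2^L$. The expectation of
  $|\Gamma y_v|^2$ is $k|y_v|^2\le1/4$. Applying Markov's inequality twice we see that, with
  probability at least $1/2$, at least $D/2$ vectors $v\in A$ satisfy $|\Gamma y_v|\le1$. Any
  $k+1\le d+1$ of the points $y_v$ are affinely independent, and almost surely so are their
  images under $\Gamma$. Fix a matrix $\Gamma$ for which both statements hold. By
  Proposition~\ref{prop:thin} there is an $L$-thin set $X$ of $2^L$ points $\Gamma y_v$ of
  norm at most~$1$. Let $Q$ be a uniformly random orthogonal $k\times k$-matrix. For $x\in X$
  the projection of $e_1$ to $QE_x$ has expected squared length $L/k=0.01$. So its length is
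  at most $0.105$ with probability at least $1-0.01/0.105^2>0.09$. By
  Lemma~\ref{lem:normal}, applied to $QX$, the points $x$ for which this happens correspond
  to a $Q\Gamma$-cap. Since $Q\Gamma$ has the same distribution as $\Gamma$, the claim
  follows.

  Put $T=1.15\sqrt L$. We call the cluster $A$ \emph{active} if the standard Gaussian vector
  $g=\Gamma c$ satisfies
  \[
  T\ \le\ g_1\ \le\ T+1 \qquad\text{and}\qquad g_2^2+\dots+g_k^2\ \le\ k\,.
  \]
  Note that $T+1\le1.16\sqrt L$. The first condition has probability at least
  $e^{-(T+1)^2/2}/3\ge e^{-0.673L}/3$. The second one is independent of it and has
  probability at least $1/k$ by Markov's inequality. Moreover, $m_A(\Gamma)$ only depends on
  the restriction of $\Gamma$ to $c^\perp$, which is independent of $\Gamma c$. Let $S$ be
  the union of largest $\Gamma$-caps, one from each active cluster. By linearity of
  expectation, and since $2>e^{0.693}$, there is a matrix $\Gamma$ for which
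  \[
  \#S\ \ge\ t\cdot\frac{e^{-0.673L}}{300L}\cdot0.045\cdot2^L\ \ge\ t\cdot\frac{e^{L/50}}{7000L}\,.
  \]
  Observe that no independence between different clusters is needed here.

  It remains to check that $S$ is in convex position. Let $w\in S$ lie in a cluster with
  center $c'$, and put $z=\Gamma(c'+y_w)$. Then $T-1\le z_1\le T+2$ and
  $|z|\le\sqrt{(T+1)^2+k}+1\le10.1\sqrt L$. If $|a-e_1|\le0.11$ then $\scp az$ differs from
  $z_1$ by at most $1.111\sqrt L$. This gives
  \begin{equation}\label{eq:range}
    0.02\sqrt L\ \le\ \scp a{\Gamma(c'+y_w)}\ \le\ 3\sqrt L\,.
  \end{equation}
  Now let $v\in S$ lie in the cluster $A$ with center $c$, choose $a$ as in \eqref{eq:cap},
  and define a linear form on $\RR^{d+1}$ by
  \[
  f(\xi)\ =\ \scp a{\Gamma\xi}-\beta\scp c\xi\,, \qquad\text{where }
  \beta=\scp a{\Gamma(c+y_v)}\,.
  \]
  For $w\in S\cap A$ we have $f(c+y_w)=\scp a{\Gamma y_w-\Gamma y_v}$, which is zero for
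  $w=v$ and positive otherwise. If $w\in S$ lies in another cluster, with center $c'$, then
  $|\scp c{c'+y_w}|\le1/200+1/2000=0.0055$. Using \eqref{eq:range} for both $w$ and $v$ we
  arrive at
  \[
  f(c'+y_w)\ \ge\ 0.02\sqrt L-3\sqrt L\cdot0.0055\ >\ 0\,.
  \]
  So $f$ vanishes at $v$ and is positive on $S\setminus\{v\}$.
\end{proof}

We can now put the two stages together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $L$ be the smallest integer with
  \[
  L\ \ge\ 10^4 \qquad\text{and}\qquad \frac d{320000}\cdot\frac{e^{L/50}}{7000L}\ \ge\ n\,.
  \]
  As $\ell>2$ we have $L=O(\ell)$.

  Suppose first that $d<100L$. Then $L'=\lceil\log n\rceil\le\ell+\log d=O(\ell)$, and
  $2\le L'\le d$ because $3\le n\le2^d$. Corollary~\ref{cor:quasi-polynomial} yields
  $\ES_d(n)\le\ES_d(2^{L'})\le2^{O(\ell^3\log\ell)}$.

  So let $d\ge100L$, and take $k$, $\delta$, and $D$ from Proposition~\ref{prop:clusters}.
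  Consider any
  \[
  N\ =\ 32Dn/\delta^2\ =\ 512kDn\ \le\ d\cdot2^{O(\ell^3\log\ell)}
  \]
  points in general position in $\RR^d$. Homogenizing and applying
  Theorem~\ref{thm:forster} we obtain an isotropic set $V$ of $N$ vectors in general
  position, with the same subsets in convex position. Apply Lemma~\ref{lem:dichotomy}. In
  the first case Lemma~\ref{lem:separated} provides at least $\delta^2N/(32D)=n$ vectors in
  convex position. In the second case Proposition~\ref{prop:clusters} does, by the choice
  of $L$.
\end{proof}

Since trivially $\ES_d(n)\ge n$, this determines the order of growth if $n$ is proportional
to the dimension.

\begin{corollary}\label{cor:linear}
  For each $\alpha>1$ there is a constant $C_\alpha$ such that
  $\alpha d\le\ES_d(\lceil\alpha d\rceil)\le C_\alpha d$ for all $d\ge2$.
\end{corollary}

\begin{proof}
  Theorem~\ref{thm:main} applies for all but finitely many $d$.
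\end{proof}

Let $M_d(n)$ be the value conjectured by Morris and Soltan. That is, $M_d(n)=\ES_d(n)$ for
$n\le\lfloor(3d+1)/2\rfloor$, and $M_d(n)=4M_d(n-d)-3$ for larger $n$.

\begin{corollary}\label{cor:MS}
  The quotient $\ES_d(n)/M_d(n)$ is bounded by an absolute constant for all $n>d\ge3$. It
  tends to zero as $n/d\to\infty$, uniformly in $d$. In particular, there is a constant
  $\alpha_0$ such that $\ES_d(n)<M_d(n)$ whenever $d\ge3$ and $n\ge\alpha_0d$.
\end{corollary}

\begin{proof}
  Let $s\ge0$ be the least integer with $n-sd\le\lfloor(3d+1)/2\rfloor$. Then $s\ge n/d-2$
  and $n-sd\ge d/2+1$, whence
  \[
  M_d(n)-1\ =\ 4^s\bigl(M_d(n-sd)-1\bigr)\ \ge\ \frac d{32}\cdot4^{n/d}\,.
  \]
  For $n\le2^d$ both claims now follow from Theorem~\ref{thm:main}. For $n>2^d$ we have
  $n/d>n/\log n$, and they follow from~\eqref{eq:shao}.
\end{proof}

An \emph{$n$-hole} of a point set consists of $n$ of its points in convex position whose
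convex hull contains no further point of the set. Valtr~\cite{Valtr92} showed that any
$\ES_d(4d+1)$ or more points in general position in $\RR^d$ contain a $(2d+1)$-hole.
Together with Corollary~\ref{cor:linear} this gives a bound of the optimal order.

\begin{corollary}
  There is a constant $C'$ such that, for all $d\ge2$, each set of at least $C'd$ points in
  general position in $\RR^d$ contains a $(2d+1)$-hole.
\end{corollary}

\begin{remark}
  At the upper end of our range, Example~\ref{ex:lower} and
  Corollary~\ref{cor:quasi-polynomial} give
  \[
  2^{(2-o(1))d}\ \le\ \ES_d(2^d)\ \le\ 2^{O(d^3\log d)}\,.
  \]
  We do not know whether $\ES_d(n)$ is bounded by a polynomial in $n$ for $d\ge\log n$. Our
  proof pays one factor $L$ in the exponent for the depth of the tree, one for the dimension
  in Lemma~\ref{lem:simplex}, and a factor $L\log L$ for the union bound in
  Lemma~\ref{lem:multi-affine}. At the lower end, it remains open whether the constant
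  $C_\alpha$ in Corollary~\ref{cor:linear} can be taken linear in $\alpha$ once $d$ is large
  compared with $\alpha$.
\end{remark}

\end{document}
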